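\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathcal V}

\title{Linear growth of Betti numbers without free quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely presented, residually finite group that is not large, although its first Betti number grows linearly along a tower of normal subgroups. As part of the proof we obtain a residually finite Rips construction whose kernel has property (T).
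\end{abstract}

\section{Introduction}

A group $G$ is \emph{large} if some subgroup $\Gamma$ of finite index has $c_1(\Gamma)\ge 2$, where the co-rank $c_1(\Gamma)$ is the greatest rank of a free quotient of $\Gamma$. A \emph{tower} in $G$ is a strictly decreasing sequence of finite index subgroups $G_i$. Writing $b_1(\Gamma)=\dim H_1(\Gamma;\Q)$, we say that $b_1$ \emph{grows linearly} along the tower if $\inf_i b_1(G_i)/[G:G_i]>0$. No faster rate is possible in a finitely generated group.

Every large group has such a tower, pulled back from a free quotient. The group $\Z\wr\Z$ shows that the converse fails for finitely generated groups. Lackenby \cite{La1} asked whether the converse holds for finitely presented groups, even when growth is measured in mod $p$ homology. We consider the form of his question with the strongest hypotheses.

\begin{question}\label{q}
Let $G$ be finitely presented and residually finite, and suppose that $b_1$ grows linearly along a tower in $G$. Must $G$ be large?
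\end{question}

The answer is yes in several cases. It is yes if the $G_i$ are normal with abelian quotients \cite{Ho,Ko}. For normal subgroups of $p$-power index, it is yes if $G$ does not have property $(\tau)$ with respect to the tower \cite{La1}. It is also yes for such subgroups if $\bigcap G_i=1$, by \cite{La2} together with L\"uck's approximation theorem \cite{Lu}. We show that in general the answer is no.

\begin{theorem}\label{main}
Let $p$ be a prime.
\begin{enumerate}
\item[\rm(1)] There is a finitely presented, residually finite group $G$, with a tower of normal subgroups $G_i$ of $p$-power index, such that $b_1(G_i)\ge [G:G_i]$ for all $i$, while $c_1(\Gamma)=1$ for every subgroup $\Gamma$ of finite index.
\item[\rm(2)] There is a hyperbolic group with all of these properties, except possibly residual finiteness.
\end{enumerate}
\end{theorem}

\begin{rem}
Leininger and Reid \cite{LR} separated $b_1$ from $c_1$ for a single 3-manifold group, and we start from their method. They choose a monodromy that acts trivially on the homology of the fiber but preserves none of its non-abelian free quotients. In their bounded examples they use commutator relations, which homology does not see, but which force images in a free group to be cyclic. We replace the cyclic group of monodromies by a Kazhdan group, and arrange commutator relations so that the obstruction survives in every subgroup of finite index. Error-correcting codes \cite{Ta,SS} enter the construction, as Lackenby \cite[Section 6]{La1} showed they must. Bridson and Kochloukova \cite{BK} discuss the weaker condition that $b_1$ be unbounded. The point of Theorem \ref{main} is to attain the maximal rate, and to do so in a residually finite group.
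\end{rem}

Section 2 contains notation and two lemmas on fixed points. In Section 3 we state Theorem \ref{rips}, which says that every finitely presented group is the quotient of a finitely presented, residually finite group by a Kazhdan normal subgroup. The basic examples are built in Section 4, and Theorem \ref{main} is deduced in Section 5. The proof of Theorem \ref{rips} is postponed to Section 6.

\section{Background and notation: Trees and representations}

\subsection{Notation}

We write $F_n$ for the free group with basis $x_1,\dots,x_n$. Representations are unitary, and $\V^L$ is the subspace of a representation $\V$ fixed by a subgroup $L$. A \emph{Kazhdan group} is a group with property (T). This property passes to quotients and extensions, and is shared by a group and its subgroups of finite index. A Kazhdan group acting on a tree fixes a vertex. See \cite{BHV} for these facts.

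Trees are simplicial and actions have no inversions. We use the following facts from \cite{Se}. A group with a bounded orbit fixes a vertex, and so does a finitely generated group of elliptic elements. The axis of a hyperbolic element lies in every subtree that the element preserves. Anything commuting with a hyperbolic element acts on its axis by a translation.

We say that $G$ satisfies $(*)$ if

\begin{quote}
every action of a finite index subgroup of $G$ on a tree has a fixed vertex or an invariant line.
\end{quote}

Such a group is not large, as one sees from the action of $F_2$ on its Cayley tree.

\subsection{Fixed points}

The first lemma is the standard way of passing from a quadratic inequality to a spectral gap; compare \cite{Oz}.

\begin{lemma}\label{gap}
Let $\V$ be a representation of $G$, let $L\le G$, and let $\Pi$ be the orthogonal projection onto $\V^L$. Let $D\ge 0$ be a bounded operator with $\V^L\cap\ker D=\V^G$, and let $c>0$. If $\|\Pi D\xi\|^2\ge c\langle D\xi,\xi\rangle$ for all $\xi\in\V^L$, then
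\[
\langle D\xi,\xi\rangle\ge c\,\dist(\xi,\V^G)^2\qquad\text{for all }\xi\in\V^L.
\]
\end{lemma}

\begin{proof}
The operator $T=\Pi D$ on $\V^L$ is positive and has kernel $\V^G$. The hypothesis says that $T^2\ge cT$, so the spectrum of $T$ misses $(0,c)$.
\end{proof}

\begin{lemma}\label{induce}
Let $L_1,L_2\le G$. Suppose that there is a constant $C$ such that
\begin{equation}\label{angle}
\dist(\xi,\V^G)\le C\big(\dist(\xi,\V^{L_1})+\dist(\xi,\V^{L_2})\big)
\end{equation}
for every vector $\xi$ in every representation $\V$ of $G$. Let a finite index subgroup $\Gamma\le G$ act on a tree. If $\Gamma\cap gL_jg^{-1}$ fixes a vertex for every $g\in G$ and $j=1,2$, then $\Gamma$ fixes a vertex.
\end{lemma}

\begin{proof}
Let $Z$ be the set of maps $u$ from $G$ to the vertices of the tree such that $u(\gamma g)=\gamma u(g)$ for $\gamma\in\Gamma$. Give $Z$ the metric
\[
\rho(u,v)=\sum_{\Gamma g\in\Gamma\backslash G}d(u(g),v(g)).
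\]
Then $G$ acts isometrically on $Z$ by $(hu)(g)=u(gh)$. Each $L_j$ fixes a point of $Z$: for each double coset $\Gamma gL_j$, choose a vertex $y_g$ fixed by $\Gamma\cap gL_jg^{-1}$, and set $u(\gamma gl)=\gamma y_g$.

Fix $u_0\in Z$ and put $\psi(h)=\rho(hu_0,u_0)$. Then $\psi$ is bounded on $L_1\cup L_2$, say by $B$. The metric on the vertices of a tree is the square of a Hilbert space distance, and hence so is $\rho$. By Schoenberg's theorem \cite[Appendix C]{BHV}, for each $t>0$ there is a unit vector $\xi$ in some representation $\V$ of $G$ with $\langle h\xi,\xi\rangle=e^{-t\psi(h)}$ for all $h$.

Elements of $L_j$ move $\xi$ by at most $\sqrt{2tB}$. The point of least norm in the closed convex hull of $L_j\xi$ is $L_j$-fixed, so $\dist(\xi,\V^{L_j})\le\sqrt{2tB}$. For small $t$, inequality (\ref{angle}) now gives $\dist(\xi,\V^G)\le 1/2$. Thus $\|h\xi-\xi\|\le1$, that is, $e^{-t\psi(h)}\ge1/2$, for all $h\in G$. So $\psi$ is bounded. Since $d(\gamma u_0(1),u_0(1))\le\psi(\gamma)$ for $\gamma\in\Gamma$, the group $\Gamma$ has a bounded orbit.
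\end{proof}

\section{Extending by Kazhdan groups}

The properties that concern us lift through extensions with Kazhdan kernel.

\begin{lemma}\label{lift}
Let $\pi\colon G\to Q$ be an epimorphism with Kazhdan kernel $K$. If $Q$ satisfies $(*)$, then so does $G$. Moreover $b_1(\pi^{-1}(Q_0))\ge b_1(Q_0)$ for every finite index subgroup $Q_0\le Q$.
\end{lemma}

\begin{proof}
Let a finite index subgroup $\Gamma\le G$ act on a tree. Its normal subgroup $\Gamma\cap K$ is Kazhdan, so the fixed set of $\Gamma\cap K$ is a non-empty $\Gamma$-invariant subtree. The action on this subtree factors through $\pi(\Gamma)$, and so has a fixed vertex or an invariant line. The last assertion is clear.
\end{proof}

One supply of such extensions is the following form of the Rips construction, due to Ollivier and Wise \cite{OW}; see also Belegradek and Osin \cite{BO}.

\begin{theorem}[\cite{OW,BO}]\label{ow}
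Every finitely presented group is the quotient of a hyperbolic group by a Kazhdan normal subgroup.
\end{theorem}

These constructions give no control over residual finiteness. Wise's version \cite{Wi} produces a residually finite group, but its kernel is merely finitely generated. We need both properties at once, and we do not know of an earlier construction that has them.

\begin{theorem}\label{rips}
For every finitely presented group $Q$ there is an exact sequence
\[
1\to K\to G\to Q\to 1
\]
in which $G$ is finitely presented and residually finite, and $K$ is Kazhdan.
\end{theorem}

We prove this in Section 6, which is independent of Sections 4 and 5.

\section{Examples: Finitely presented groups}

\begin{theorem}\label{tanner}
Let $\Lambda$ be a finitely presented Kazhdan group. There is a finitely presented group $G_\Lambda$ satisfying $(*)$, and an epimorphism $r\colon G_\Lambda\to\Lambda$, such that
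\[
b_1(r^{-1}(\Lambda_0))\ge[\Lambda:\Lambda_0]
\]
for every subgroup $\Lambda_0\le\Lambda$ of finite index.
\end{theorem}

\subsection{The construction}

Set $\delta=2^{-16}$ and $\epsilon=\delta/4$. We first need a code that works over all abelian groups simultaneously. The usual random construction \cite{SS} provides one.

\begin{lemma}\label{code}
Let $d$ be a positive multiple of $4$. There is a quotient $A$ of the free abelian group on $a_1,\dots,a_d$ by $d/4$ relations with the following property. Every non-trivial homomorphism from $A$ to an abelian group is non-trivial on more than $\delta d$ of the $a_i$.
\end{lemma}

\begin{proof}
For each $i$, choose four elements of $\{1,\dots,d/4\}$, all choices being uniform and independent. Let $h_{ji}$ be the number of times that $j$ is chosen for $i$. The relations are $\prod_i a_i^{h_{ji}}=1$, one for each $j$.

Call $I\subset\{1,\dots,d\}$ \emph{bad} if $1\le w=|I|\le\delta d$ and no value occurs exactly once among the $4w$ choices made for $I$. In that case at least $2w$ of these choices repeat an earlier one. Given the earlier choices, each does so with probability at most $16w/d$. The expected number of bad sets is therefore at most
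\[
\sum_{1\le w\le\delta d}\Big(\frac{ed}{w}\Big)^w2^{4w}\Big(\frac{16w}{d}\Big)^{2w}
\le\sum_{w\ge1}\Big(\frac{e}{16}\Big)^w<1 .
\]
Fix an outcome with no bad sets. Let $\chi$ be a non-trivial homomorphism and put $I=\{i:\chi(a_i)\ne1\}$. If $|I|\le\delta d$, then some relation involves exactly one $a_i$ with $i\in I$, and with exponent $1$. This forces $\chi(a_i)=1$, a contradiction.
\end{proof}

In a representation $\V$ of $\Lambda$, let $\Pi$ be the projection onto $\V^\Lambda$. We choose a list $s_1,\dots,s_d$ of elements of $\Lambda$, with $4\mid d$, and a fixed point free involution $i\mapsto\bar\imath$ with $s_{\bar\imath}=s_i^{-1}$, such that in every representation
\begin{equation}\label{mix}
\|M-\Pi\|\le\epsilon,\qquad\text{where } M=\frac1d\sum_i s_i .
\end{equation}
To find the list, take a finite symmetric generating set $S$ and put $M_0=\frac12\big(1+|S|^{-1}\sum_{s\in S}s\big)$. By property (T), $\|M_0-\Pi\|\le\theta$ for some $\theta<1$ independent of the representation. Choose $k$ with $\theta^k\le\epsilon$. The self-adjoint operator $M_0^k$ is the average over a finite list of group elements. Take two copies of this list and two copies of the list of inverses.

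With $A$ as in Lemma \ref{code}, define
\[
G_\Lambda=\big\langle\,\Lambda*A\ \big|\ a_i=s_ia_{\bar\imath}s_i^{-1},\quad [A,\,s_iAs_i^{-1}]=1\quad(1\le i\le d)\,\big\rangle .
\]
This group is finitely presented, and killing $A$ defines a retraction $r\colon G_\Lambda\to\Lambda$. We keep the name $A$ for the image of $A$ in $G_\Lambda$. Note that $a_i\in A\cap s_iAs_i^{-1}$.

\begin{lemma}\label{betti}
If $[\Lambda:\Lambda_0]=n<\infty$, then $b_1(r^{-1}(\Lambda_0))\ge dn/4$.
\end{lemma}

\begin{proof}
Let $X=\Lambda/\Lambda_0$, with base point $x_0$. Consider the homomorphisms $G_\Lambda\to\Q^X\rtimes\Lambda$ that are the identity on $\Lambda$ and send each $a_i$ to some $f_i\in\Q^X$. There are $dn$ unknowns $f_i(x)$.

The commutator relations hold automatically, and the other relations of $A$ impose $dn/4$ homogeneous linear equations. The relations $a_i=s_ia_{\bar\imath}s_i^{-1}$ for $i$ and for $\bar\imath$ are equivalent, so these impose $dn/2$ more. The space of solutions thus has dimension at least $dn/4$.

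Evaluation at $x_0$ is a homomorphism $\Q^X\rtimes\Lambda_0\to\Q$. Hence each solution gives, linearly, a homomorphism $r^{-1}(\Lambda_0)\to\Q$. It sends $\lambda a_i\lambda^{-1}$ to $f_i(\lambda^{-1}x_0)$ for every $\lambda\in\Lambda$, and so determines the solution.
\end{proof}

\subsection{Actions on trees}

The next lemma bounds the angle between two spaces of fixed vectors, in the spirit of \cite{EJ}. Its proof is an operator form of the distance estimate for Tanner codes \cite{Ta,SS}.

\begin{lemma}\label{key}
Let $\V$ be a representation of $G_\Lambda$, and let $E$ be the projection onto $(\V^A)^\perp$. Then
\[
\|E\xi\|^2\ge(\delta-\epsilon)\dist(\xi,\V^{G_\Lambda})^2\qquad\text{for all }\xi\in\V^\Lambda.
\]
In particular, {\rm(\ref{angle})} holds with $G=G_\Lambda$, $L_1=\Lambda$ and $L_2=A$.
\end{lemma}

\begin{proof}
Let $e_i$ be the projection onto the orthogonal complement of the vectors fixed by $a_i$. Lemma \ref{code} applies to the unitary characters of $A$, so the spectral theorem gives $\sum_ie_i\ge\delta d\,E$.

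The projections $E$ and $E_i=s_iEs_i^{-1}$ commute, because $A$ and $s_iAs_i^{-1}$ commute. Both dominate $e_i$, because $a_i$ lies in both groups. Hence $e_i\le EE_i$. For $\xi\in\V^\Lambda$ we have $E_i\xi=s_iE\xi$, and so by (\ref{mix})
\[
\delta\|E\xi\|^2\le\frac1d\sum_i\langle E_i\xi,E\xi\rangle=\langle ME\xi,E\xi\rangle\le\|\Pi E\xi\|^2+\epsilon\|E\xi\|^2 .
\]
Since $\Lambda$ and $A$ generate $G_\Lambda$, Lemma \ref{gap} with $D=E$ gives the inequality.

For an arbitrary $\xi\in\V$, apply the inequality to $\Pi\xi$. Since $\|E\Pi\xi\|\le\|E\xi\|+\|\xi-\Pi\xi\|$, we obtain (\ref{angle}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tanner}]
By Lemma \ref{betti}, only $(*)$ remains to be proved. Let a finite index subgroup $\Gamma\le G_\Lambda$ act on a tree. For $g\in G_\Lambda$, put $A_g=\Gamma\cap gAg^{-1}$, and call $g$ \emph{active} if $A_g$ contains a hyperbolic element.

Suppose first that no $g$ is active. Then each $A_g$, being finitely generated, fixes a vertex. So does each of the Kazhdan groups $\Gamma\cap g\Lambda g^{-1}$. By Lemmas \ref{key} and \ref{induce}, $\Gamma$ fixes a vertex.

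Suppose now that active elements exist. If $g$ is active, the hyperbolic elements of the abelian group $A_g$ share an axis $\ell(g)$, on which $A_g$ acts by translations. Activity and the line $\ell(g)$ depend only on the subgroup $gAg^{-1}$, and $\ell(\gamma g)=\gamma\ell(g)$ for $\gamma\in\Gamma$.

Let $\mathcal L$ be the set of these lines, and let $\V$ be the representation of $G_\Lambda$ induced from $\ell^2(\mathcal L)$. Its vectors are the functions $f\colon G_\Lambda\to\ell^2(\mathcal L)$ with $f(\gamma g)=\gamma f(g)$ for $\gamma\in\Gamma$, and
\[
\|f\|^2=\sum_{\Gamma g}\|f(g)\|^2,\qquad (hf)(g)=f(gh).
\]
Define a non-zero vector $\xi\in\V$ by letting $\xi(g)$ be the basis vector corresponding to $\ell(g)$ if $g$ is active, and $0$ otherwise.

Let $g$ be active. Translation along $\ell(g)$ is a non-zero homomorphism $A_g\to\Z$, and it extends to a homomorphism $gAg^{-1}\to\Q$. By Lemma \ref{code}, the extension is non-zero on $ga_ig^{-1}$ for more than $\delta d$ values of $i$. For each such $i$, some power of $ga_ig^{-1}$ lies in $\Gamma$ and is hyperbolic with axis $\ell(g)$. This power also lies in $A_{gs_i}$, so $\xi(gs_i)=\xi(g)$. It follows that $\langle M\xi,\xi\rangle\ge\delta\|\xi\|^2$, and (\ref{mix}) gives
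\begin{equation}\label{big}
\|\Pi\xi\|^2\ge(\delta-\epsilon)\|\xi\|^2 .
\end{equation}

On the other hand, each $a\in A$ centralizes $s_iAs_i^{-1}$, so $\xi(gas_i)=\xi(gs_i)$ for all $g$. This says that $s_i\xi\in\V^A$. Therefore $EM\xi=0$, and
\begin{equation}\label{small}
\|E\Pi\xi\|=\|E(\Pi-M)\xi\|\le\epsilon\|\xi\| .
\end{equation}
If $\V^{G_\Lambda}=0$, then Lemma \ref{key} applied to $\Pi\xi$, together with (\ref{big}) and (\ref{small}), gives $\epsilon^2\ge(\delta-\epsilon)^2$. This is false, so $\V^{G_\Lambda}\ne0$.

A non-zero invariant vector in $\V$ is a constant function whose value is $\Gamma$-invariant. Hence some line $\ell\in\mathcal L$ has finite $\Gamma$-orbit. Let $\Gamma'$ be the kernel of the action on this orbit. It has finite index in $\Gamma$, so it contains a hyperbolic element with axis $\ell$. This element preserves every line in the orbit, so each of them contains $\ell$ and is equal to $\ell$. Thus $\Gamma$ preserves $\ell$.
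\end{proof}

\section{Examples: Residually finite and hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda_i$ be the principal congruence subgroup of level $p^i$ in $\mathrm{SL}_3(\Z)$, and put $\Lambda=\Lambda_1$. This is a finitely presented Kazhdan group, in which the $\Lambda_i$ form a tower of normal subgroups of $p$-power index.

Let $\pi\colon G\to G_\Lambda$ be the epimorphism given by Theorem \ref{rips} for part (1), or by Theorem \ref{ow} for part (2). Put $G_i=(r\circ\pi)^{-1}(\Lambda_i)$. By Theorem \ref{tanner} and Lemma \ref{lift}, $b_1(G_i)\ge[G:G_i]$ and $G$ satisfies $(*)$. Hence $c_1(\Gamma)\le1$ for every $\Gamma$ of finite index. Equality holds because $b_1(\Gamma)\ge b_1(G)\ge1$.
\end{proof}

Condition $(*)$ says more than that $G$ is not large.

\begin{corollary}
For the groups $G$ just constructed, every epimorphism from a finite index subgroup onto $\Z$ has finitely generated kernel.
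\end{corollary}

\begin{proof}
The subgroup is finitely presented. By a theorem of Bieri and Strebel \cite{BS}, the epimorphism is therefore the one associated to an HNN decomposition with finitely generated base group. The action on the Bass--Serre tree is transitive on edges and fixes no vertex, so by $(*)$ the tree is a line. The base group is then the kernel.
\end{proof}

\begin{rem}
By \cite{La2,Lu}, the tower in Theorem \ref{main}(1) cannot be replaced by a tower of normal subgroups of $p$-power index with trivial intersection. We do not know whether $G$ can be taken to be linear, or to be both hyperbolic and residually finite.
\end{rem}

\section{The proof of Theorem \ref{rips}}

We start with the kernel $N$ in Wise's construction, and enlarge it to a Kazhdan group of outer automorphisms of $N*F_n$.

\subsection{Property (T)}

Let $N$ be a group with a finite generating set $U$. For $u\in N$, the \emph{twist} $\tau_i(u)$ is the automorphism of $N*F_n$ that sends $x_i$ to $x_iu$ and fixes $N$ and the other $x_j$. Each $\tau_i$ is a homomorphism, and the images of $\tau_i$ and $\tau_j$ commute for $i\ne j$. Let $\Aut(F_n)$ act on $N*F_n$ fixing $N$, and let $R_n(N)$ be the group generated by $\Aut(F_n)$ and the twists.

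Let $\Sigma=\SAut(F_n)$. This is the subgroup of index two in $\Aut(F_n)$ generated by the Nielsen transvections $x_j\mapsto x_jx_k^{\pm1}$ and $x_j\mapsto x_k^{\pm1}x_j$. It contains the even permutations of the basis.

We need the quantitative form of the theorem of Kaluba, Kielak and Nowak \cite{KKN}. There is a constant $c>0$ such that, for all sufficiently large $n$, the Kazhdan constant of $\Sigma$ with respect to the transvections is at least $c/\sqrt n$. That is,
\begin{equation}\label{kkn}
\max_s\|s\eta-\eta\|\ge\frac{c}{\sqrt n}\,\dist(\eta,\V^\Sigma)
\end{equation}
for every vector $\eta$ in every representation $\V$ of $\Sigma$, where $s$ ranges over the transvections.

\begin{theorem}\label{T}
The group $R_n(N)$ is Kazhdan for all sufficiently large $n$.
\end{theorem}

The conjugacy relation in the proof is of the kind used by Gersten \cite{Ge}. A general criterion for property (T) in sequences of groups has recently appeared in \cite{FSS}; we have not checked whether it covers $R_n(N)$.

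\begin{proof}
Take $n\ge4$, and let $R$ be generated by $\Sigma$ and the twists. Even permutations permute the $\tau_i$ transitively, so $R$ is generated by $\Sigma$ and $\tau_i(U)$ for any single $i$. Inversion of $x_1$ normalizes $\Sigma$ and commutes with $\tau_2(U)$. Thus $R$ has index at most two in $R_n(N)$, and it suffices to show that $R$ is Kazhdan.

Let $I\subset\{1,\dots,n\}$ and $i\in I$. Let $\alpha\in\Sigma$ send $x_j$ to $x_jx_i$ for $j\in I\setminus\{i\}$ and fix the other basis elements. Evaluating on the basis gives
\begin{equation}\label{conj}
\alpha^{-1}\tau_i(u)\,\alpha=\prod_{j\in I}\tau_j(u).
\end{equation}

Let $\V$ be a representation of $R$, let $\Pi$ be the projection onto $\V^\Sigma$, and let $\xi\in\V^\Sigma$. Fix $u\in U$, and consider the commuting normal operators $z_i=1-\tau_i(u)$. By (\ref{conj}), the number $m=\langle\prod_{j\in I}\tau_j(u)\,\xi,\xi\rangle$ is the same for all non-empty $I$. Expanding the product therefore gives
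\[
\langle z_1z_2z_3z_4\xi,\xi\rangle=\|\xi\|^2-m ,
\]
and the real part of this is $\frac12\|z_1\xi\|^2$. By the Cauchy--Schwarz inequality and normality, the left side has absolute value at most $\|z_1z_2\xi\|\,\|z_3z_4\xi\|$. The even permutation $(13)(24)$ shows that these two factors are equal. Hence
\begin{equation}\label{pair}
\|z_1z_2\xi\|^2\ge\tfrac12\|z_1\xi\|^2 .
\end{equation}

Now put
\[
D_i=\sum_{u\in U}(1-\tau_i(u))^*(1-\tau_i(u)),\qquad
\eta_i=D_i\xi,\qquad q=\langle D_1\xi,\xi\rangle .
\]
Since $0\le D_i\le4|U|$, we have $\|\eta_i\|^2\le4|U|q$. The operator $D_1D_2$ is a sum, over pairs $(u,v)\in U^2$, of products of two commuting positive operators. Keeping only the terms with $u=v$ and using (\ref{pair}), we get $\langle\eta_1,\eta_2\rangle\ge q/2$. By symmetry the same holds for $\langle\eta_i,\eta_j\rangle$ whenever $i\ne j$. So the average $\eta=\frac1n\sum_i\eta_i$ satisfies
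\[
\|\eta\|^2\ge\frac{n-1}{n}\cdot\frac q2\ge\frac{3q}{8}.
\]

A transvection $s$ involving $x_j$ and $x_k$ commutes with $D_i$ for $i\notin\{j,k\}$, and so fixes $\eta_i$ for these $i$. Thus
\[
\|s\eta-\eta\|\le\frac2n\big(\|\eta_j\|+\|\eta_k\|\big)\le\frac{8\sqrt{|U|q}}{n}.
\]
Take $n$ so large that (\ref{kkn}) holds and $n\ge512|U|/c^2$. Then
\[
\|\eta-\Pi\eta\|^2\le\frac{64|U|q}{c^2n}\le\frac q8 .
\]
The $\eta_i$ are $\Sigma$-translates of $\eta_1$, so $\Pi\eta=\Pi D_1\xi$. We conclude that $\|\Pi D_1\xi\|^2\ge q/4$.

Suppose that $\V^R=0$. Since $\V^\Sigma\cap\ker D_1=\V^R$, Lemma \ref{gap} gives $\langle D_1\xi,\xi\rangle\ge\|\xi\|^2/4$ for all $\xi\in\V^\Sigma$. If $\xi_k$ were a sequence of almost invariant unit vectors for $R$, we would have $\langle D_1\xi_k,\xi_k\rangle\to0$, and also $\|\xi_k-\Pi\xi_k\|\to0$ by (\ref{kkn}). This contradicts the inequality for $\Pi\xi_k$. Hence $R$ is Kazhdan.
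\end{proof}

\subsection{The extension}

An extension of Kazhdan groups is Kazhdan, so by Theorem \ref{ow} it is enough to prove Theorem \ref{rips} when $Q$ is hyperbolic. In particular $Q$ is then of type $F_3$. We may also assume that $Q$ is not residually finite, since otherwise $G=Q$ will do.

Wise \cite{Wi} constructs an exact sequence
\[
1\to N\to H\to Q\to1
\]
in which $N$ is finitely generated and $H$ is torsion-free, hyperbolic and residually finite. By our assumption on $Q$, the group $N$ is non-trivial and $H$ is non-elementary. The centralizer of $N$ in $H$ is then trivial, for otherwise $N$ would be an infinite cyclic normal subgroup.

Replace $N$ and $H$ by their direct products with the symmetric group $S_3$. Then $H$ is still finitely presented and residually finite, and $N$ is still finitely generated with trivial centralizer in $H$. In addition, $N$ is now freely indecomposable and not infinite cyclic. Conjugation embeds $H$ in $\Aut(N)$ as the full preimage of a subgroup of $\Out(N)$ isomorphic to $Q$.

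Choose $n\ge4$ so that $R_n(N)$ is Kazhdan, and put $W=N*F_n$. By the Kurosh subgroup theorem, every automorphism of $W$ takes $N$ to a conjugate of $N$. As $N$ is its own normalizer in $W$, restriction defines an epimorphism
\[
\varrho\colon\Out(W)\to\Out(N).
\]
Define
\[
G=\varrho^{-1}(Q),\qquad K=\ker\varrho ,
\]
so that $G/K\cong Q$.

By the generating theorem of Fouxe-Rabinovitch (see \cite{Gi}), $\Out(W)$ is generated by the images of $R_n(N)$ and of $\Aut(N)$, where $\Aut(N)$ fixes $F_n$. (The remaining standard generators, which conjugate $N$ by a basis element, differ from elements of $\Aut(F_n)$ by inner automorphisms.) The group $\Aut(N)$ normalizes $R_n(N)$, and $R_n(N)$ fixes $N$ pointwise. So $K$ is generated by the images of $R_n(N)$ and of the inner automorphisms of $N$.

Conjugation of $N$ by $u\in N$ has the same outer class as the automorphism that fixes $N$ and sends every $x_i$ to $u^{-1}x_iu$. This automorphism lies in $R_n(N)$. Therefore $K$ is a quotient of $R_n(N)$, and $K$ is Kazhdan.

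\subsection{Finite presentability}

We use the following three results.
\begin{itemize}
\item (Guirardel--Levitt \cite[Sections 4 and 5]{GL}.) The group $\Out(W)$ acts on a contractible simplicial complex, the spine of the outer space of $W$, with finitely many orbits of simplices. Each simplex stabilizer has a subgroup of finite index of the form $N^{k-1}\rtimes\Aut(N)$, with $k\ge1$ and $\Aut(N)$ acting diagonally. On this subgroup $\varrho$ is the natural projection to $\Out(N)$.
\item (The 1-2-3 theorem \cite{BHMS}.) Suppose that two finitely presented groups map onto a group of type $F_3$, and that one of the two kernels is finitely generated. Then their fiber product is finitely presented.
\item (Brown \cite{Br}.) A group is finitely presented if it acts on a simply connected complex with finitely many orbits of cells, finitely presented vertex stabilizers and finitely generated edge stabilizers.
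\end{itemize}

Every simplex stabilizer maps onto $\Out(N)$, so $K$ is transitive on each $\Out(W)$-orbit of simplices. Hence $G$ has finitely many orbits of simplices.

The stabilizer of a simplex in $G$ has a subgroup of finite index $N^{k-1}\rtimes H$. The map $(u_1,\dots,u_{k-1};h)\mapsto(u_1h,\dots,u_{k-1}h,h)$ identifies this subgroup with the fiber product of $k$ copies of $H$ over $Q$. That fiber product is finitely presented, by the 1-2-3 theorem and induction on $k$. By Brown's theorem, $G$ is finitely presented.

\subsection{Residual finiteness}

Write $\ad(h)$ for conjugation by $h$. Let $\widetilde G$ be the group of automorphisms $\phi$ of $W$ whose restriction to $N$ is $\ad(h_\phi)$ for some $h_\phi\in H$. The element $h_\phi$ is unique, and $G=\widetilde G/\ad(N)$.

Regard $W$ as a subgroup of $H*F_n$. Extend each $\phi\in\widetilde G$ to a map $\tilde\phi$ of $H*F_n$ that acts on $H$ by $\ad(h_\phi)$. This respects composition, so $\phi\mapsto\tilde\phi$ is a homomorphism $\widetilde G\to\Aut(H*F_n)$. Put
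\[
\Theta(\phi)=\ad(h_\phi)^{-1}\,\tilde\phi .
\]
Since $\tilde\phi(h_\psi)=h_\phi h_\psi h_\phi^{-1}$, we have
\[
\Theta(\phi)\Theta(\psi)=\ad(h_\phi)^{-1}\ad(h_\phi h_\psi h_\phi^{-1})^{-1}\tilde\phi\tilde\psi
=\ad(h_\phi h_\psi)^{-1}\tilde\phi\tilde\psi=\Theta(\phi\psi).
\]

The kernel of $\Theta$ contains $\ad(N)$. Conversely, if $\Theta(\phi)=1$, then $h_\phi x_1h_\phi^{-1}=\phi(x_1)$ lies in $N*F_n$. The normal form for free products gives $h_\phi\in N$, and so $\phi\in\ad(N)$. Thus $G$ embeds in $\Aut(H*F_n)$.

A free product of residually finite groups is residually finite \cite{Gr}, and so is the automorphism group of a finitely generated residually finite group \cite{Ba}. Hence $G$ is residually finite. This completes the proof of Theorem \ref{rips}, and with it that of Theorem \ref{main}.\qed

\end{document}
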